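\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}
\newtheorem*{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sn}{s}
\DeclareMathOperator{\cs}{c}

\begin{document}

\begin{center}
{\bf\LARGE \'Ecalle-Voronin invariants and the\\[1.2ex]
Birkhoff conjecture for algebraic billiards}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that an arc of algebraic curve whose billiard has an analytic first
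integral near a single tangent line lies on a conic. We deduce the
Birkhoff-Poritsky conjecture for algebraic ovals: if a neighbourhood of the
boundary is foliated by caustics, then the oval is an ellipse. Both results
also hold for outer billiards. The obstructions are \'Ecalle-Voronin invariants
and Borel-plane residua attached to the singular points of the complexified
billiard.
\end{abstract}

\section{Residua and invariants of some reversible parabolic germs}

This section contains two divergence results in one variable. In
Section~2 they will become obstructions to the integrability of a billiard.

Following Dudko and Sauzin \cite{DS}, we use the formal Borel transform with
non-integer exponents,
\[
f=\sum_{n\ge0}c_nv^{\alpha-n}\ \longmapsto\
\hat f=\sum_{n\ge0}c_n\frac{\zeta^{n-\alpha-1}}{\Gamma(n-\alpha)},
\qquad\alpha\in\R .
\]
It turns $\dd/\dd v$ into multiplication by $-\zeta$, hence the shift
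$v\mapsto v+1$ into multiplication by $\ee^{-\zeta}$. If $f$ converges, then
$\zeta^{\alpha+1}\hat f$ is entire.

\begin{Def}
Let $b\in v^\alpha\C\{v^{-1}\}$. The \emph{residua} of the equation
\begin{equation}\label{diff}
f(v+1)-f(v)=b(v)
\end{equation}
are the numbers $S_\omega=2\pi\I\,\hat b(\omega)$, where $\omega=2\pi\I m$,
$m\ge1$ and $\arg\omega=\frac\pi2$.
\end{Def}

\begin{Lm}\label{Lres}
Let $s>0$, $s\notin\Z$. If $b=v^s$ or $b=v(v^2-\frac14)^s$, then \eqref{diff}
has no convergent solution $f\in v^\alpha\C\{v^{-1}\}[v]$.
\end{Lm}

\begin{proof}
A convergent solution gives $\hat b=(\ee^{-\zeta}-1)\hat f$, so all residua
vanish. In the first case $\hat b=\zeta^{-s-1}/\Gamma(-s)$ has no zero. In the
second, the binomial series and the duplication formula give
\[
\hat b(\zeta)=\frac{\sqrt\pi}{2\Gamma(-s)}\,\zeta^{-s-1/2}\,I_{-s-3/2}(\zeta/2),
\]
where $I_\nu$ is the modified Bessel function. Thus $S_{2\pi\I m}$ is a
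non-zero multiple of $J_{-s-3/2}(\pi m)$. But
$\sqrt m\,|J_{-s-3/2}(\pi m)|\to\frac{\sqrt2}{\pi}|\sin\frac{\pi s}2|\ne0$
as $m\to\infty$.
\end{proof}

\begin{Def}
For $r\in\R\setminus\{0,1\}$, let $\tau_r$ be the non-trivial involution of
$(\C,0)$ which preserves the Morse function $u_r(z)=(1+rz)(1+z)^{-r}$.
We set $\sigma_\lambda(z)=-z/(1+\lambda z)$ and
$g_{r,\lambda}=\sigma_\lambda\circ\tau_r$.
\end{Def}

The germ $g_{r,\lambda}$ is tangent to the identity, so it is the time-one map
of a formal vector field $\log g_{r,\lambda}$. This field converges exactly when
the germ is the identity or its \'Ecalle-Voronin invariants vanish
\cite{Eca,Vor}.

\begin{Prop}
Let $\lambda\in\{0,1\}$. If $\log g_{r,\lambda}$ converges, then
$r\in\{2,\frac12,-1\}$.
\end{Prop}

\begin{proof}
We drop the indices and suppose that $\log g$ converges for some other~$r$.
In the variable $Z=1/z$ we have $u=(Z+r)Z^{r-1}(Z+1)^{-r}$ and
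$\sigma Z=2m-Z$, with $m=-\lambda/2$. Call $a_1<a_2<a_3$ the points $0,-1,-r$.
Then $a_2\neq a_*:=\frac12(a_1+a_3)$, and $m$ is one of the $a_j$ or the
midpoint of two of them. Changing $Z$ into $-Z$ if necessary, we are in one of
the cases
\[
\text{(a) } m=a_3\text{ or }m=\tfrac12(a_2+a_3),\qquad
\text{(b) } m=a_*>a_2,\qquad
\text{(c) } m=a_2>a_* .
\]
Write $a_2=\mu_1a_1+\mu_3a_3$ with $\mu_1+\mu_3=1$, so that $\mu_1\ne\mu_3$.
Since $\log u=O(Z^{-2})$, it is a constant multiple of
\[
L(Z)=\mu_1\log(Z-a_1)-\log(Z-a_2)+\mu_3\log(Z-a_3)
=-\int_\R\frac{B(t)\,\dd t}{(Z-t)^2},
\]
where $B\ge0$ is the tent function with support $[a_1,a_3]$ and slopes
$\mu_1,-\mu_3$. This is a Schwarz-Christoffel map. It sends the upper
half-plane $\HH$ conformally onto
\[
\{-\pi\mu_1<\IM w<\pi\mu_3\}\setminus(-\infty,0].
\]
The intervals $(a_1,a_2)$ and $(a_2,a_3)$ go to the lower and upper edges, and
the two outer intervals go to the slit. The curve $\Gamma=L^{-1}((0,\infty))$
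runs from $\infty$ to $a_2$, where $\arg(Z-a_2)\to\pi\mu_3$. Put
\[
\sigma^*Z=2m-\bar Z,\qquad \tau^*Z=L^{-1}\big(\overline{L(Z)}\big),\qquad
M(w)=\sigma^*L^{-1}(\bar w).
\]
Near $\infty$ in $\HH$ we have $g=\sigma^*\tau^*=M\circ L$, and we use this
formula to continue~$g$. The map $M$ sends $\{0<\IM w<\pi\mu_1\}$ conformally
onto a domain $P\subset\HH$, whose boundary in $\HH$ is $\sigma^*\Gamma$.

Let $x\ge m$. As $m\ge\max(a_2,a_*)$, the function $t\mapsto B(x-t)-B(x+t)$ is
non-negative for $t>0$ and not identically zero. The integral formula therefore
gives
\begin{equation}\label{sign}
\IM L>0\ \text{ on }\HH\cap\{\RE Z\ge m\},\qquad
L(\sigma Z)<L(Z)\ \text{ for real }Z>\sigma a_1 .
\end{equation}
In particular $P\cup\sigma^*\Gamma\subset\{\RE Z>m\}$. Also, $g$ is an analytic
diffeomorphism of $(a_3,\infty)$ onto $(\sigma a_1,\infty)\subset(a_3,\infty)$
with $g(Z)>Z$. At infinity, $g(Z)=Z+c+O(1/Z)$ with
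$c=2m-\frac23(a_1+a_2+a_3)>0$.

The one-form dual to $\log g$ is odd under $\sigma$, hence has no residue. Its
odd primitive is a real meromorphic germ $v=Z/c+O(1)$ at $\infty$, with
\[
v\circ\sigma=-v,\qquad v\circ g=v+1,\qquad v\circ\tau=-v-1 .
\]
Thus, near $\infty$, we have $\RE v=0$ on the line $\ell=\{\RE Z=m\}$ and
$\RE v=\frac12$ on $\sigma^*\Gamma$. The formula $v=v\circ g^n-n$ extends $v$ to
a real analytic function on $(a_3,\infty)$ with $v'>0$.

\medskip\noindent\emph{Case (a).}
If $\theta_{ij}\in(0,\pi)$ is the angle under which $[a_i,a_j]$ is seen from
$Z\in\HH$, then $\IM L=\theta_{23}-\mu_1\theta_{13}$. Let
$Z\in P\cup\sigma^*\Gamma$. Since $\RE Z>m\ge\frac12(a_2+a_3)$ and
$\IM L(\sigma^*Z)\le0$,
\[
0<\IM L(Z)<\theta_{23}(Z)\le\theta_{23}(\sigma^*Z)<\pi\mu_1 .
\]
So $g$ maps $P\cup\sigma^*\Gamma$ into $P$. By Vitali's theorem $g^n\to\infty$
on $P$. Hence $v$ extends analytically to $P\cup\sigma^*\Gamma$, and
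$\RE v=\frac12$ on the whole of $\sigma^*\Gamma$.

This curve meets $\R$ at $\sigma a_2$ with angle $\pi\mu_1$. If $m=a_3$, then
$\sigma a_2>a_3$, so $v$ is real and conformal there, which forces
$\mu_1=\frac12$. Otherwise $\sigma a_2=a_3$ and
$g(Z)-\sigma a_1\sim C(Z-a_3)^{\mu_3/\mu_1}$ with $C>0$. Then
$g(\sigma^*\Gamma)$, on which $\RE v=\frac32$, meets $\R$ at $\sigma a_1>a_3$
with angle $\pi\mu_3$, which forces $\mu_3=\frac12$. Both conclusions are
excluded.

\medskip\noindent\emph{Case (b).}
Here $\mu_3<\mu_1$ and $\sigma a_1=a_3$. Let
$Q=\{\RE Z>m\}\setminus[a_3,\infty)$. By Schwarz reflection and \eqref{sign},
$L$ continues to a map $Q\to\{0<\IM w<2\pi\mu_3\}$, and $M$ to a map
$\{0<\IM w<2\pi\mu_1\}\to Q$. So $g(Q)\subset Q$. By Vitali's theorem, applied
after uniformizing $Q$, all orbits tend to the upper end of $Q$ at infinity.
Hence $v$ extends to $Q$, and $V=v\circ M-1$ is holomorphic and non-constant on
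$\{0<\IM w<2\pi\mu_1\}$.

By analytic continuation $\RE(V\circ L)=0$ on the whole of $\ell$. At its lower
end, $Z=m-\I/y$ with $y\to0^+$, we have
\[
L=2\pi\I\mu_3+b_0y^2+2\I b_1y^3+O(y^4),\qquad
b_0=\int B>0,\quad b_1=\int(t-m)B(t)\,\dd t<0 .
\]
As $V$ is holomorphic at $2\pi\I\mu_3$, there are $C\ne0$ and $d\ge1$ such that
\[
V\circ L-V(2\pi\I\mu_3)=Cy^{2d}\big(1+2\I d\,(b_1/b_0)\,y+O(y^2)\big).
\]
This cannot be purely imaginary for all small $y>0$.

\medskip\noindent\emph{Case (c).}
Here $\theta:=\mu_1/\mu_3<1$. We now regard $v$ as a variable, and let $F$ be
the inverse germ at $\infty$. Let $y_0\ge0$ be minimal such that $F$ extends to
a holomorphic map $\{\IM v>y_0\}\to\HH$. On this half-plane
\[
F(-\bar v)=\sigma^*F(v),\qquad L(F(-1-\bar v))=\overline{L(F(v))},
\]
so that $|\IM L\circ F|<\pi\mu_1$. Let $E$ be the closure in the sphere of
$\{Z\in\HH:\IM L<\pi\mu_1\}$. The map $\tau^*$ is a continuous involution of
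$E$, locally anticonformal except at $a_1,a_2,a_3,\infty$. By the identity
$F(v)=g^N(F(v-N))$, $F$ extends continuously to $\IM v=y_0$, with values in
$E\cap\sigma^*E$. The real points of this set are
$(-\infty,\sigma a_3]\cup\{a_2\}\cup[a_3,\infty)$.

Looking at $F(v_*+N)$ for large $N$, we see that $F(v_*)$ is never one of the
fixed points $a_2,\infty$ of $g$. We also see that $F(v_*)\in[a_3,\infty)$
forces $v_*$ to be real and determined by $F(v_*)$. The same holds for
$(-\infty,\sigma a_3]$ by symmetry. If $y_0>0$, then $F$ would map the line
$\IM v=y_0$ into $\HH$, so $g$ would be holomorphic at all its values there,
and $F$ would extend further. Hence $y_0=0$.

Let $v_0$ be the unique point where $F=a_3$. Then $F$ is real and conformal at
$v_0+1$, where it equals $\sigma a_1>a_3$. Since $\ee^{L/\mu_1}$ is a local
coordinate at $a_1$, the function
\[
\phi(t)=\exp\big(L(F(v_0+t))/\mu_1\big)
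\]
extends holomorphically to $t=0$, with $\phi=c_1t(1-c_2t+\cdots)$, $c_1>0$,
$c_2\in\R$. The harmonic function $\IM\log(\phi(t)/t)$ is bounded on $\HH$. Its
boundary values are $0$ for $t>0$, at most $0$ for $t<0$, and $-\pi$ near
$-\infty$. By Hopf's lemma, $c_2>0$.

As $\ee^{L/\mu_3}$ is a local coordinate at $a_3$, $F(v_0+t)$ is a conformal
function of $\phi(t)^\theta$, so $F$ is branched at $v_0$. By the relation
$F(v-1)=\tau^*\sigma^*F(v)$, the same is true of $F(v_0-j+t)$ for
$j=0,1,\dots$, up to and including the first $j$ for which
$F(v_0-j)\in\{\sigma a_1,\sigma a_3\}$. Such a $j$ exists, because $F$ is
unbranched near $-\infty$. The value $\sigma a_1$ is only taken at $v_0+1$, so
$F(v_0-j)=\sigma a_3$ and $v_0-j=-v_0$. But $F(-v_0+t)=\sigma^*F(v_0-\bar t)$ is
a conformal function of $(-\phi(-t))^\theta$. Therefore
\[
\big(-\phi(-t)/\phi(t)\big)^\theta=1+2\theta c_2t+O(t^2)
\]
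is a holomorphic function of $\phi(t)^\theta$. Consequently $n=1/\theta$ is an
integer, $n\ge2$.

It remains to exclude this possibility. The function $U=\ee^{(n+1)L}$ is now a
polynomial of degree $n+1$ in $1/(Z-a_2)$. Up to a common factor, its roots are
$1$ ($n$ times) and $-1/n$, so their centroid is not the centre $0$ of $\sigma$.
Choose an affine function $y$ of $1/(Z-a_2)$ which vanishes at the centroid and
such that $\sigma y=1-y$.

Let $y_j=y\circ g^j$. Then $y_j$ is one of the $n$ roots of
$U(y)=U(1-y_{j+1})$ other than $1-y_{j+1}$. Continue along the real axis until
$g(Z)=\sigma a_1$. There $y_1,\dots,y_N$ are holomorphic functions of $g(Z)$,
while $y_0$ has a branch point of order~$n$. Hence
$[\C(y_0,\dots,y_N):\C(y_1,\dots,y_N)]=n$, and the field
$k=\C(y_0,\dots,y_N)$ has degree $n^N$ over $\C(y_N)$. Its embeddings over
$\C(y_N)$ thus realise all the successive choices of roots. Near $y_N=\infty$
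these choices are
\[
y_j=\zeta_j(1-y_{j+1})+O(1/y_N),\qquad \zeta_j^{n+1}=1,\quad\zeta_j\ne1 .
\]
The constant term of $y_0$ is $\sum_{j<N}(-1)^je_j$, where
$e_j=\zeta_0\cdots\zeta_j$. Take a real linear form which is injective on the
$(n+1)$-th roots of unity, maximal at some $e_+\ne1$ and minimal at $e_-$. The
sequence $(e_j)=(e_+,e_-,e_+,\dots)$ is admissible, and no other sequence gives
the same constant term. So one embedding of $\C(y_0,y_N)$ has a unique
extension to $k$, which means that $k=\C(y_0,y_N)$.

Hence, for every $N$, $F(v)$ is a rational function of $F(v-N)$ and $F(v+N)$.
For $N$ large this makes $F$ meromorphic at $v_0$, a contradiction.
\end{proof}

The end of case (c) is an instance of the singularity confinement test of
\cite{GRP}. The germs $g_{r,\lambda}$ are the quotients by scaling of
Glutsyuk's quasihomogeneous billiards \cite{Glu21,Glu21b}, for which he
determined when a \emph{rational} integral exists. The Proposition only assumes
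convergence near the fixed point.

\section{The formal logarithm of the billiard map of an algebraic curve}

Let $\gamma$ be a real analytic arc with non-vanishing curvature. We treat the
ordinary billiard ($\kappa=1$) and the outer billiard ($\kappa=0$) together.
For $\kappa=1$, a pair $(\ph,p)$ stands for the oriented line with normal angle
$\ph$ and signed distance $p$ to the origin, $h(\ph)$ is the support function
of $\gamma$, and $(\cs,\sn)=(\cos,\sin)$. For $\kappa=0$, $(\ph,p)$ are affine
coordinates in which $\gamma$ is a graph $p=h(\ph)$, and
$(\cs(\delta),\sn(\delta))=(1,\delta)$. In both cases $\rho=h''+\kappa h\ne0$.
The map
\[
\Pi(\psi,\delta)=\big(\psi+\delta,\ h(\psi)\cs(\delta)+h'(\psi)\sn(\delta)\big)
\]
parametrizes the lines through a point of $\gamma$, resp.\ the points of a
tangent to $\gamma$. It has a fold along $\delta=0$, with deck involution
$\tau$. The billiard map is $T=\sigma\circ\tau$, where
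$\sigma(\psi,\delta)=(\psi,-\delta)$. It is analytic across $\delta=0$ and
preserves
\[
\Omega=\Pi^*(\dd p\wedge\dd\ph)=\rho(\psi)\sn(\delta)\,\dd\psi\wedge\dd\delta .
\]
Taylor's formula gives
$T=\big(\psi+2\delta+O(\delta^2),\ \delta-\frac{2\rho'}{3\rho}\delta^2+O(\delta^3)\big)$.
In the coordinates $x=\int\rho^{1/3}\dd\psi$, $y=2\rho^{1/3}\delta$, which go
back to Lazutkin \cite{Laz}, this becomes
\begin{equation}\label{laz}
T(x,y)=\big(x+y+O(y^2),\ y+O(y^3)\big).
\end{equation}

The operator $T^*-\id$ raises the order in $y$, so
\[
\xi=\log T=\sum_{n\ge1}\tfrac{(-1)^{n-1}}n\,(T^*-\id)^n
\]
is a well-defined vector field, formal in $y$ with coefficients analytic in
$x$. It does not depend on the coordinates. It preserves $\Omega$, because each
Taylor coefficient of $(\exp t\xi)^*\Omega-\Omega$ is a polynomial in $t$ which
vanishes on $\Z$. Thus $i_\xi\Omega=\dd H$ for a unique formal series $H$
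vanishing on $y=0$. This series is $T$-invariant and equals $y^3$ times a unit.
Up to a constant factor, $H^{2/3}$ is the interpolating Hamiltonian of Marvizi
and Melrose \cite{MM}.

\begin{Th}\label{Tloc}
Suppose that $\gamma$ is contained in an algebraic curve. For either billiard,
the following are equivalent:
\begin{itemize}
\item[--] $T$ has a non-constant analytic first integral near some point
$(\psi_0,0)$;
\item[--] $\log T$ converges near some point $(\psi_0,0)$;
\item[--] $\gamma$ is an arc of a conic.
\end{itemize}
\end{Th}

\begin{Th}\label{Tglob}
Let $\gamma$ be a closed convex real analytic curve of positive curvature,
contained in an algebraic curve, and not an ellipse. Then either billiard has
isolated periodic orbits arbitrarily close to the boundary $\delta=0$. In
particular, no one-sided neighbourhood of $\delta=0$ is foliated by essential
invariant circles, and no inner neighbourhood of $\gamma$ is foliated by convex
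caustics.
\end{Th}

A point of period $q$ is called isolated if it is isolated among the fixed
points of $T^q$. No transverse regularity is required of the foliations.

\begin{Rem}
The Birkhoff-Poritsky conjecture \cite{Por} states that only ellipses have a
foliation by caustics near the boundary. It was proved when the whole phase
cylinder is foliated \cite{Bia}, and for centrally symmetric tables foliated up
to a circle of $4$-periodic points \cite{BM22}. Versions for tables close to an
ellipse are in \cite{ADK,KS,Kov}. Theorem~\ref{Tglob} needs neither symmetry nor
closeness to an ellipse, and the neighbourhood may be arbitrarily thin. It does
not settle the conjecture for non-algebraic tables.
\end{Rem}

\begin{Rem}
The closest results to Theorem~\ref{Tloc} are the solutions of Bolotin's
polynomial conjecture \cite{Bol} by Bialy, Mironov and Glutsyuk
\cite{BM17,Glu21}, and of Tabachnikov's outer analogue \cite{Tab} by Glutsyuk
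and Shustin \cite{GS}. They assume a \emph{polynomial} integral, which forces
$\gamma$ to be algebraic. Their conclusion that a curved arc in the plane is a
conic is thus a special case of Theorem~\ref{Tloc}. The plan of examining the
branches of the complex curve one at a time comes from these papers. Complex
singularities were also used in \cite{DR}, for perturbations of ellipses.

Theorem~\ref{Tloc} concerns germs, so it is not a consequence of rigidity for
closed tables. It fails for $C^\infty$ integrals, which exist for every germ
\cite{Mel,Glu24}. These comparisons refer to the billiard literature known to
us, which ends in 2025.
\end{Rem}

From \cite{DS} we take the idea of measuring the divergence of a parabolic
normalization by residua at $2\pi\I\Z$, in spaces of series with non-integer
exponents. After a blow-up, $T$ induces a germ $g_{r,\lambda}$ on the
exceptional curve, and the Proposition shows that it has a non-zero invariant
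unless the branch is modelled on a conic. In that case the first fractional
term of the branch leads to equation~\eqref{diff}, for which the series of
residua of \cite{DS} reduces to its first term and can be evaluated.

\begin{proof}[Theorem~\ref{Tloc} implies Theorem~\ref{Tglob}]
For a closed curve, the coordinates of \eqref{laz} are global, and after
rescaling $x\in\R/\Z$. (For $\kappa=0$, $x$ is the affine arc length.)

We begin with the last assertion. Convex caustics give invariant graphs over
$\delta=0$, and essential invariant circles of a twist map are graphs by
Birkhoff's theorem. Suppose that disjoint invariant graphs cover
$\{0\le y<y_0\}$. The lift of $T$ acts on each of them as an increasing map of
$x$, and by the twist property a higher graph gives a larger map. So the first
component $x_q(x,y)$ of $T^q$ is strictly increasing in $y$. If $(x_*,y_*)$ is
$q$-periodic, with $x_q=x_*+p$, then for each $x$ near $x_*$ there is $y$ near
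$y_*$ with $x_q(x,y)=x+p$. This point and its image lie on the same graph, so
they coincide. Hence no periodic point is isolated.

It is thus enough to prove the following lemma, which does not use
algebraicity.

\begin{Lm}\label{Lnewton}
If no periodic point near the circle $y=0$ is isolated, then $T$ has a
non-constant analytic first integral near this circle.
\end{Lm}

\begin{proof}[Proof of Lemma~\ref{Lnewton}]
We use a Newton scheme in which the hypothesis makes the resonant terms
quadratically small, in the spirit of R\"ussmann \cite{Rus} and Ito \cite{Ito}.
Since $\sigma T\sigma=T^{-1}$, the hypothesis holds for both signs of $y$.

Given $n$, truncate $H$ at a high order. The Hamiltonian field of the truncation
is analytic, equals $y$ times a non-vanishing field with closed orbits, and its
time-one map is $T+O(y^n)$. Take as new coordinates $(x,y)$ its angle and its
frequency. Then
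\[
T=(x+y,y)+O(y^n),\qquad\Omega=A'(y)\,\dd y\wedge\dd x
\]
for $|\IM x|<4a$ and $y$ small, where $a>0$ and $A'$ has a simple zero at~$0$.
Let $S(x,y)=(x+y/2,y)$ and write $T=S\Phi S$. The map $\Phi$ is \emph{exact}:
the form $\Phi^*(A\,\dd x)-A\,\dd x$ is closed and has zero period on the
circles $y=\text{const}$. For $\eps$ small and $2\le s\le3$, put
\begin{gather*}
\mathcal A_s=\{\eps/s<|y|<s\eps\},\qquad
\mathcal B_s=\{|\IM x|<sa,\ y\in\mathcal A_s\},\\
\mathcal D_s=\{|\IM x|+\tfrac12|\IM y|<sa,\ y\in\mathcal A_s\},
\end{gather*}
so that $S^{\pm1}\mathcal D_s\subset\mathcal B_s$.

\emph{One step.} Suppose that $\Phi=\id+(f_1,f_2)$ is real and exact, that
$|f_j|\le e$ on $\mathcal D_s$, and that $|A'|$ is comparable to $\eps$ on
$\mathcal A_s$. Fix $0<d<1$ and $N\ge1$. We write $u\lesssim w$, or
$u=\mathcal O(w)$, for $|u|\le C(N/d\eps)^{C_0}w$, where $C_0$ is absolute and
$C$ does not depend on $\eps,e,d,N$. We assume that $e$ is smaller than the
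inverse of such a factor. We decrease $s$ a bounded number of times, by $d$ in
total, and use Cauchy's estimates freely.

The closed form $\Phi^*(A\,\dd x)-A\,\dd x-\dd(Af_1)$ equals
$A'(f_2\,\dd x-f_1\,\dd y)+\mathcal O(e^2)$. Write it as
$\dd W-A'\nu(y)\,\dd y$, with $W=\sum_{k\ne0}W_k(y)\ee^{2\pi\I kx}$. Setting
$X_W=(-\partial_yW,\partial_xW)/A'$, we get
\[
(f_1,f_2)=X_W+(\nu,0)+\mathcal O(e^2),\qquad \nu\lesssim e,\qquad
W_k\lesssim e\,\ee^{-2\pi|k|sa+\pi|k\IM y|}.
\]

Let $1\le q\le N$ and $\omega=p/q\in\mathcal A_s$ with $p\in\Z$, and write
$T^q=(x_q,y_q)$. By Rouch\'e's theorem, for $|\IM x|<sa$ the equation $x_q=x+p$
has a unique solution $y=Y(x)$ near $\omega$. It is holomorphic in $x$, and
$Y-\omega\lesssim e$. By exactness,
\[
\int_0^1\big(A(y_q(x,Y(x)))-A(Y(x))\big)\,\dd x=0 ,
\]
so $y_q(x,Y(x))-Y(x)$ has a real zero. This zero is a periodic point, so it is
not isolated, and the function vanishes identically. Summing $f_2$ along the
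orbit, we find
$\sum_{j<q}\partial_xW(x+(j+\frac12)\omega,\omega)\lesssim e^2$ on the strip.
Hence
\begin{equation}\label{reson}
W_k(p/k)\lesssim e^2\,\ee^{-2\pi|k|sa}
\qquad\text{for }0<|k|\le N,\ p/k\in\mathcal A_s .
\end{equation}
For these $k$, set
\[
R_k(y)=\sum_{p/k\in\mathcal A_s}W_k(p/k)\,\frac{\sin\pi(ky-p)}{\pi(ky-p)},
\qquad \chi_k=\frac{W_k-R_k}{2\I\sin\pi ky}.
\]
By \eqref{reson}, $R_k\lesssim e^2\ee^{-2\pi|k|sa+\pi|k\IM y|}$. The function
$\chi_k$ is holomorphic and $\chi_k\lesssim e\,\ee^{-2\pi|k|sa}$. This is clear
outside the discs of radius $cd\eps/N$ centred at the points $p/k$ (with $c$ a
small constant), and follows inside them from the maximum principle. Thus
$\chi=\sum_{0<|k|\le N}\chi_k\ee^{2\pi\I kx}$ is real, $\chi\lesssim e$ on
$\mathcal B_s$, and
\[
W-\chi\circ S+\chi\circ S^{-1}\lesssim e^2+e\,\ee^{-cNd}
\qquad\text{on }\mathcal D_s .
\]

Let $\Psi$ be the map $(x,y)\mapsto(x,y-\nu(y))$ followed by the time-one map of
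$X_\chi$. Then $\Psi-\id\lesssim e$ on $\mathcal B_s$, and
$\Psi^{-1}T\Psi=S\Phi_+S$ with
$\Phi_+=(S^{-1}\Psi^{-1}S)\,\Phi\,(S\Psi S^{-1})$. To first order, the two outer
factors add $-X_{\chi\circ S}+X_{\chi\circ S^{-1}}-(\nu,0)$ to $\Phi-\id$.
Therefore
\[
\Phi_+-\id\lesssim e^2+e\,\ee^{-cNd}\qquad\text{on }\mathcal D_s .
\]
Moreover $\Phi_+$ is real and exact for $A_+(y)=A(y-\nu(y))$, and
$A_+'-A'\lesssim e$.

\emph{Iteration.} Start with $s=3$ and $e_0=\eps^{n-1}$. Take $d_j=2^{-j-1}$,
$N_j=\lceil|\log e_j|/cd_j\rceil$ and $e_{j+1}=e_j^{3/2}$. If $n$ is large in
terms of $C_0$ and $\eps$ is small, all the steps can be performed. The
compositions of the maps $\Psi$ converge on $\mathcal B_2$ to a real map,
$\eps^2$-close to the identity, which conjugates $T$ to $(x+y,y)$.

The second component of its inverse is a first integral on
$\{|\IM x|<a,\ \frac23\eps<|y|<\frac32\eps\}$. At real points it equals the
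rotation number, so the integrals obtained for different $\eps$ agree. They
define a bounded holomorphic function for small $y\ne0$, which extends across
$y=0$.
\end{proof}

By Theorem~\ref{Tloc}, an algebraic oval with such an integral is an ellipse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tloc}]
Conics have the classical quadratic integrals. If $\xi$ converges, then $H$ is
an integral. So we assume that an integral exists, and prove that $\gamma$ is a
conic.

Let $\Sigma$ be the compact Riemann surface of $h$, viewed as an algebraic
function of $\ph$ (for $\kappa=0$) or of $\ee^{\I\ph}$ (for $\kappa=1$). Let
$\Sigma^*$ be the set where $\ph$ is a finite local coordinate, $h$ is finite
and $\rho\ne0$. It has finite complement, hence is connected. The map $T$ is
holomorphic near $\Sigma^*\times\{0\}$, where it has locally the
form~\eqref{laz}.

\begin{Lm}\label{Lprop}
The field $\xi$ converges near every point of $\Sigma^*\times\{0\}$.
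\end{Lm}

\begin{proof}[Proof of Lemma~\ref{Lprop}]
We first continue the integral. Suppose that \eqref{laz} holds uniformly for
$|x|<4R$, and that $I$ is an integral on the bidisc $|x|,|y|<\varrho$, with
$\varrho<R$. For $\eps$ small, consider
\[
\mathcal U=\{|x|<3R,\ \ \eps/2<|y|<2\eps,\ \
\operatorname{dist}(x,\R y)<\varrho/4\}.
\]
For $(x,y)\in\mathcal U$, the integers $n$ with $|x+ny|<\varrho/2$ form a
non-empty interval and are $O(1/\eps)$. For these $n$,
\[
T^n(x,y)=\big(x+ny+O(\eps),\ y+O(\eps^2)\big).
\]
Thus $\tilde I=I\circ T^n$ does not depend on $n$. It is holomorphic on
$\mathcal U$ and equals $I$ when $|x|<\varrho/2$.

Let $|x_1|<R$. For $|y|=\eps$, the number
$x_1+\bar x_1y^2/\eps^2=2y\RE(x_1/y)$ lies on $\R y$ and has modulus less than
$2R$. So
\[
G(u,a,y)=\tilde I(u+ay^2,y)
\]
is holomorphic for $|y|$ near $\eps$ and $(u,a)$ near the segment from $(0,0)$
to $(x_1,\bar x_1/\eps^2)$. Its Laurent coefficients of negative index in $y$
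vanish for $(u,a)$ near $(0,0)$, hence identically. Therefore $G$ extends to
$|y|\le\eps$. Since $\partial_aG=y^2\partial_uG$, the function $G(x-ay^2,a,y)$
is locally independent of $a$, and it continues $I$ along $[0,x_1]\times\{0\}$.
As $R$ does not depend on $\varrho$, the set of points of $\Sigma^*$ near which
a non-constant integral exists is both open and closed.

Now let $I$ be such an integral. Then $\xi I=0$, and by \eqref{laz} the terms of
lowest order give $I=c_0+c_ky^k(1+O(y))$ with constants $c_0$ and $c_k\neq0$.
Taking a $k$-th root, we get an integral $J=y+O(y^2)$. The field $\eta$ defined
by $i_\eta\Omega=J\,\dd J$ is holomorphic, non-vanishing and $T$-invariant. In
coordinates $(\vartheta,J)$ with $\eta=\partial_\vartheta$, we have
$T=(\vartheta+c(J),J)$ with $c(0)=0$. So $\xi=c(J)\,\partial_\vartheta$
converges.
\end{proof}

Next we blow up at a point of $\Sigma\setminus\Sigma^*$. According to the
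behaviour of $\ph$ there, we replace $(\ph,p)$ by the following coordinates.
\[
\begin{array}{l|c|c|c}
&X&Y&\lambda(X)\\ \hline
\kappa=0,\ \ph\to\ph_0&\ph-\ph_0&p&0\\
\kappa=0,\ \ph\to\infty&\ph&p&0\\
\kappa=1,\ \ph\to\ph_0&\tan(\ph-\ph_0)&p/\cos(\ph-\ph_0)&2X^2/(1+X^2)\\
\kappa=1,\ \ee^{\pm\I\ph}\to0&\ee^{\pm2\I\ph}&p\,\ee^{\pm\I\ph}&1
\end{array}
\]
The curves $\Pi(\psi,\cdot)$ become the tangent lines to the graph $Y=Y(X)$ of
$h$. Let $X$ now denote the abscissa of the point of tangency, and replace
$\delta$ by the variable $z$ for which
\[
\Pi(X,z)=\big(X(1+z),\ Y(X)+zXY'(X)\big).
\]
A direct computation gives $\sigma(X,z)=(X,\sigma_{\lambda(X)}(z))$, with
$\lambda$ as in the table. We denote by $\lambda_0\in\{0,1\}$ the limit of
$\lambda$ at our point.

There is a local coordinate $t$ on $\Sigma$ with $X=t^q$, $q\in\Z^*$, and $Y$ is
meromorphic in $t$. Deleting the terms in $X^0$ and $X^1$ from $Y$, or
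multiplying $Y$ by a constant, does not change $T$. After doing so,
\[
Y=X^r\beta(t),\qquad\beta\in\C\{t\},\quad\beta(0)=1,\quad r\ne0,1 .
\]

\begin{Lm}\label{Lbranch}
We have $r\in\{2,\frac12,-1\}$. Suppose moreover that $X\to0$. If $r=2$, then
$\beta$ is holomorphic in $X$. If $(r,\lambda_0)=(\frac12,0)$, then
$\beta=1+O(X)$.
\end{Lm}

\begin{proof}[Proof of Lemma~\ref{Lbranch}]
The involution $\tau$ preserves $t(1+z)^{1/q}$ and
\[
\frac{Y(X(1+z))-Y(X)-zXY'(X)}{X^r(1+z)^r}=z^2\,\Delta(t,z),
\]
where $\Delta$ is holomorphic and $\Delta(0,0)=\frac12r(r-1)\neq0$. In the
coordinates $(t(1+z)^{1/q},z\sqrt\Delta)$ it changes the sign of the second
variable. Since $z^2\Delta(0,z)=1-u_r(z)$, it follows that $T$ is holomorphic
at $(t,z)=(0,0)$, preserves the curve $t=0$, and induces $g_{r,\lambda_0}$ on
it. Also $T=(t+O(tz),\,z+O(z^2))$.

The coefficients of $\xi$, as a series in $z$, are therefore holomorphic on a
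fixed disc $|t|\le t_0$. By Lemma~\ref{Lprop} and compactness, they grow at most
geometrically on $|t|=t_0$. By the maximum principle, $\xi$ converges near
$(0,0)$. Its restriction to $t=0$ is $\log g_{r,\lambda_0}$, and the Proposition
gives the first assertion.

Now let $X\to0$, and let $(r,\lambda_0)$ be one of the three pairs in the table
below. Let $T_0$ and $\Pi_0$ be the maps obtained for $\beta=1$ and
$\lambda=\lambda_0$. Then $T_0$ preserves $G_0=I_0\circ\Pi_0$ and sends $v$ to
$v+1$.
\[
\begin{array}{c|c|c|c|c}
(r,\lambda_0)&I_0(X,Y)&v&G_0&b(v)\\ \hline
(2,0)&X^2-Y&1/(2z)&X^2/(4v^2)&v^{1+s}\\
(\frac12,0)&Y^2-X&1/z&X/(4v^2)&v^{1+2s}\\
(2,1)&X-Y/X&1/z+\frac12&X/(v^2-\frac14)&v(v^2-\frac14)^s
\end{array}
\]
Let $l\in\{1,2\}$ be the degree of $G_0$ in $X$. Suppose that $\beta$ is not
holomorphic in $X$, and let $cX^s$ be its first non-zero term with $s\notin\Z$.
Let $\mathcal R$ be the ring of convergent series in $(t,z)$ in which all
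non-integer exponents of $X$ are at least $s$. It is stable under
$X\partial_X$, $\partial_z$ and composition with $\sigma$ and $\tau$.

We have $\Pi^*(\dd X\wedge\dd Y)=-zX^2Y''\,\dd X\wedge\dd z$. Up to a constant,
$\dd\ph\wedge\dd p$ is $\dd X\wedge\dd Y$ times $1$, $(1+X^2)^{-3/2}$ or
$X^{-3/2}$. Hence, in all three cases, $\Omega$ is
$X^{3l/2}z\,\frac{\dd X}X\wedge\dd z$ times a unit of $\mathcal R$. Also
$\xi(X)/X=2z+O(z^2)$ belongs to $\mathcal R$. Integrating in $z$, we find that
the first integral $I=H^{2/3}$ is $X^lz^2$ times a unit of $\mathcal R$. The
restriction of $I/G_0$ to $t=0$ is invariant under $v\mapsto v+1$, so it is a
constant, which we normalize to~$1$.

Put $D=I_0\circ\Pi\circ\sigma-I$. Then $X^{-l}D$ belongs to $\mathcal R$ and
vanishes at $t=0$. As $\Pi\circ\sigma\circ T=\Pi$,
\begin{equation}\label{cohom}
D\circ T-D=I_0\circ\Pi-I_0\circ\Pi\circ\sigma .
\end{equation}
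We compare the terms of degree $l+s$ in $X$. Let $D_s$ be this term in $D$. On
the left of \eqref{cohom} we get $D_s\circ T_0-D_s$, because the terms of $D$ of
degrees $l+1,l+2,\dots$ only produce non-integer degrees $\ge l+1+s$. On the
right we get, respectively,
\[
-2c(2+s)X^{2+s}z,\qquad 4c(1+s)X^{1+s}z,\qquad
-c(1+s)X^{1+s}\Big(z+\frac z{1+z}\Big).
\]
Dividing by the invariant $G_0^{1+s/l}$, we see that a constant multiple of
$D_s/G_0^{1+s/l}$ is a convergent solution of \eqref{diff}, with $b$ as in the
table.

For $r=2$ this contradicts Lemma~\ref{Lres}. For $r=\frac12$, that lemma forces
$2s\in\Z$. Since $Y$ has no term in $X^1$, we get $s\ge\frac32$.
\end{proof}

To conclude, let
\[
w=\rho^{-2/3},\qquad K=\frac{\dd^2w}{\dd\ph^2}+4\kappa w .
\]
The function $K^3$ is meromorphic on $\Sigma$ and holomorphic on $\Sigma^*$. We
check that it is bounded near the other points. The Puiseux series
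$\tilde w=(Y'')^{-2/3}$ has leading exponent $0$, $1$ or $2$ in $X$, for $r=2$,
$\frac12$ or $-1$ respectively.
\begin{itemize}
\item[--] If $\ph\to\ph_0$, then $w$ is a constant multiple of
$\tilde w/(1+\kappa X^2)$. By Lemma~\ref{Lbranch}, $\tilde w$ is holomorphic, or
$CX+O(X^2)$, or $O(X^2)$. So $w$ and its first two derivatives are bounded.
\item[--] If $\kappa=0$ and $\ph\to\infty$, then $w=O(X^2)$, so $w''$ is
bounded.
\item[--] If $\ee^{\pm\I\ph}\to0$, then $w$ is a constant multiple of
$\tilde w/X$, and $K=4\big(1-(X\partial_X)^2\big)w$. For $r\neq2$, $w$ is
bounded. For $r=2$, $\tilde w$ is holomorphic and the operator kills $1/X$.
\end{itemize}
Hence $K$ is constant, that is, $w'''+4\kappa w'=0$.

For $\kappa=0$ this is Monge's equation $\big((h'')^{-2/3}\big)'''=0$ of conics.
For $\kappa=1$ it says that $w$ is a quadratic form in $(\cos\ph,\sin\ph)$. If
its determinant $d$ is not zero, then $\sqrt w/d$ solves $h''+h=w^{-3/2}$, so
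$\gamma$ lies on a central conic. If $d=0$, then $w$ is a multiple of
$\cos^2(\ph-\ph_1)$, a multiple of $1/\cos(\ph-\ph_1)$ is a solution, and
$\gamma$ lies on a parabola.
\end{proof}

\end{document}
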